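\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\QED}{\hfill$\square$}
\newcommand{\ee}{{\rm e}}
\newcommand{\ii}{{\rm i}}
\newcommand{\eps}{\epsilon}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eff}{^{\rm eff}}
\newcommand{\no}[1]{{:}#1{:}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cZ}{\mathcal Z}

\title{\Large\bf Wen's edge theory to all orders and the\\ Calogero-Sutherland model from the Laughlin state}
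\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive Wen's theory of the fractional quantum Hall edge from the Laughlin state at filling $1/3$, to all orders in the inverse radius of the droplet: every neutral local observable acts on the edge states as an asymptotic series of local fields of a chiral boson.
This proves, for this state, the locality conjectures of Dubail, Read and Rezayi on edge state inner products and of Fern, Bondesan and Simon on edge Hamiltonians.
It also shows that an anharmonic trap does not lead to the quantum Benjamin-Ono equation proposed by Wiegmann.
The missing term is produced by an inverse-square repulsion. At the Calogero-Sutherland value of its coupling, the edge Hamiltonian converges to the collective field Hamiltonian of the deformed Calogero-Sutherland model, and the super Jack states of Atai and Langmann become its eigenstates.
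The proofs use the recently established spectral gap of the pseudopotential Hamiltonian, and they apply at any odd inverse filling for which such a gap exists.
\end{abstract}

\section{Introduction}
Wen's theory \cite{Wen} describes the edge of a quantum Hall droplet at filling $1/m$ by a chiral boson with modes $\alpha_k$. Many authors have connected this edge to the Calogero-Sutherland (CS) model \cite{AI,IR,YZZ,BAW}. Up to a function of the charge $\alpha_0$, the collective field Hamiltonian of that model at coupling $m=\nu^2$ is
\begin{equation}\label{H3}
\cH^{\nu,3}=\nu\cT+(1-\nu^2)\cC,
\end{equation}
where
\begin{equation}\label{LTC}
\cL\equiv\sum_{k>0}\alpha_{-k}\alpha_k,\quad
\cT\equiv\frac13\sum_{\substack{j,k,l\neq0\\ j+k+l=0}}\no{\alpha_j\alpha_k\alpha_l}+2\alpha_0\cL,\quad
\cC\equiv\sum_{k>0}k\,\alpha_{-k}\alpha_k .
\end{equation}
Atai and Langmann \cite{AL} showed that $\cH^{\nu,3}$ acts on products of Wen's electron and quasi-hole operators as the deformed CS Hamiltonian, and they constructed eigenstates from super Jack polynomials. Their work takes Wen's theory as given. Whether a two-dimensional droplet of electrons actually produces $\cH^{\nu,3}$ is a different question. To answer it one has to derive the edge theory from the electrons, beyond leading order.

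We do this for the Laughlin droplet \cite{La} with $N$ electrons and radius $R=\sqrt{mN}$. Let $A(r,\theta)$ be a neutral local observable placed at the point $r\ee^{\ii\theta}$. We prove that, on the edge states,
\begin{equation}\label{intro1}
A(R+x,\theta)\sim(\text{ground state expectation})+\sum_{j\geq1}R^{-j}F_j(x,\theta).
\end{equation}
Here $F_j$ is a normal ordered polynomial of dimension at most $j$ in $J(\theta)=\sum_k\alpha_k\ee^{\ii k\theta}$ and its derivatives. Its coefficients are independent of $N$ and decay rapidly in $x$; see Theorem~\ref{Thm:Main}. In words: {\em Wen's theory, with local corrections only, is exact to all orders in $1/R$.}

Our first application is to the inner products of edge states. Dubail, Read and Rezayi \cite{DRR} conjectured that their Gram matrix is the exponential of a local boundary action; see also \cite{FBS1}. Theorem~\ref{Thm:Gram} proves this.

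Our second application is to the dynamics. Wiegmann \cite{Wi} argued that the curvature of the confining potential leads to the quantum Benjamin-Ono equation, whose Hamiltonian contains the non-local term $\cC$. Fern, Bondesan and Simon \cite{FBS2} conjectured instead that the edge Hamiltonian is local, and their numerical work and that of Nardin and Carusotto \cite{NC1,NC2} supports this. Theorem~\ref{Thm:Local} decides the question in favor of locality. In particular, the quartic trap acts as
\begin{equation}\label{intro2}
\sum_i(|z_i|^2-R^2)^2\;\longrightarrow\;\nu\cT+(4-2m)\cL\qquad(N\to\infty).
\end{equation}
This is a free fermion Hamiltonian, as anticipated in \cite{NC2}, and $\cC$ is absent.

Our third application is to power-law interactions, including the Coulomb one; see Theorem~\ref{Thm:Long}. An inverse-square interaction supplies exactly the term $\cC$. For $m=3$,
\begin{equation}\label{intro3}
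\sum_i(|z_i|^2-3N)^2+\sum_{i<j}\frac{36N}{1+|z_i-z_j|^2}\;\longrightarrow\;\cH^{\nu,3}\qquad(N\to\infty).
\end{equation}
The system studied in \cite{AL} is thus realized by electrons in the plane; see Corollary~\ref{Cor:CS}.

The leading order of the inner products corresponds to the central limit theorem for the two-dimensional Coulomb gas, which is known for all $m$ \cite{LS,BBNY}. We know of no earlier proof of locality of the corrections for $m>1$. We borrow three tools: energy filtering and clustering estimates for gapped systems \cite{Ha,HK}, the algebra of area preserving deformations \cite{CTZ}, and the idea of fixing coefficients by translation invariance \cite{FBS1,FBS2}. The central new step is Lemma~\ref{Lem:q}. It identifies the boson annihilation operators with the inverse power sums $\sum_iz_i^{-k}$, up to errors smaller than any power of $1/R$. It takes the place of the screening hypothesis in \cite{DRR}, and it leads to an explicit formula for the series \eqref{intro1}.

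Section~\ref{sec:model} defines the model. Section~\ref{sec:Main} states and proves the main result. Sections~\ref{sec:Gram} and~\ref{sec:Ham} contain the applications, and Section~\ref{sec:Con} some remarks. Technical estimates are in Appendix~\ref{app}.

We add a word on scope. The one deep input is the spectral gap \eqref{gap}, proved for $m=3$ in \cite{OAI}. Our results are therefore unconditional at filling $1/3$, and conditional on \eqref{gap} for odd $m\geq5$. They concern states whose excess charge and angular momentum are arbitrary but fixed as $N\to\infty$. As in \cite{FBS2}, traps and interactions are projected to the zero modes of the pseudopotential Hamiltonian, which is the limit where they are weak.

\medskip\noindent{\bf Notation:} We write $\jb x\equiv1+|x|$ and $dw\equiv d^2w/\pi$. Adjoints are denoted by $*$ for electrons and by $\dag$ for bosons, and $c^\#$ means $c$ or $c^*$. The symbol $\sim$ denotes an asymptotic series in $\eps\equiv1/R$, and $\simeq$ denotes equality up to $O(\eps^K)$ for every $K$. Constants $C,c>0$ and $q$ may change from line to line but never depend on $N$.

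\section{The Laughlin droplet}\label{sec:model}

\subsection{Definition and basic facts}
The lowest Landau level is the space of entire functions in $L^2(\ee^{-|z|^2}dz)$, with orthonormal basis $e_j=z^j/\sqrt{j!}$. Let $c_j$ be the corresponding annihilation operators on the fermion Fock space. We use the one-body operators
\[
p_k\equiv\sum_iz_i^k,\qquad p_k^*=\sum_i\partial_i^k,\qquad L\equiv\sum_iz_i\partial_i .
\]
Identities involving them are understood as identities of quadratic forms. Magnetic translations act by $\tau_wA\equiv D_wAD_w^*$ with $D_w\equiv\exp(\bar wp_1-wp_1^*)$. On one particle, $D_w^*zD_w=z+w$ and $D_w^*\partial D_w=\partial+\bar w$. We define
\begin{equation}
A(r,\theta)\equiv\ee^{-\ii\theta L}(\tau_rA)\,\ee^{\ii\theta L}=\sum_kA_k(r)\ee^{\ii k\theta},
\end{equation}
so that $A_k(r)$ lowers $L$ by $k$. The electron field is $c(w)\equiv\tau_wc_0=\ee^{-|w|^2/2}\sum_je_j(w)c_j$. With $n\equiv c_0^*c_0$, a potential $\sum_iV(z_i)$ acts in the lowest Landau level as $\int V(w)\,\tau_wn\,dw$.

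Fix an odd positive integer $m=\nu^2$. For odd $\ell$, let $b_{\ell,d}$ annihilate the normalized pair state proportional to $(z_1-z_2)^\ell(z_1+z_2)^{d-\ell}$. Haldane's pseudopotential Hamiltonian \cite{Hal} is
\begin{equation}\label{H}
H\equiv\sum_{\ell<m}\sum_{d\geq\ell}b_{\ell,d}^*b_{\ell,d}=2\sum_{\ell<m}\int\tau_w(b_{\ell,\ell}^*b_{\ell,\ell})\,dw .
\end{equation}
Its kernel $\cZ$ is spanned by the products of $\prod_{i<j}(z_i-z_j)^m$ with symmetric polynomials. Let $P$ be the projection onto $\cZ$, let $\Omega_N$ be the normalized $N$-particle Laughlin state, and let $\omega_N(A)\equiv\langle\Omega_N,A\Omega_N\rangle$.

The {\em level} of a homogeneous zero mode is the degree of its symmetric polynomial. For $d\leq N$, the states $p_{\lambda_1}p_{\lambda_2}\cdots\Omega_N$, with $\lambda$ a partition of $d$, form a basis of level $d$. The operators $p_k$ and $c(w)$ preserve $\cZ$. The operators $p_1$, $p_1^*$ and $L$ commute with $P$. Moreover, $p_1^*\Omega_N=0$ and $\|p_1\Omega_N\|^2=N$.

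We assume throughout that, for some $\gamma>0$,
\begin{equation}\label{gap}
H^2\geq\gamma H\quad\text{for all particle numbers and all angular momenta.}
\end{equation}
For $m=3$ this holds with $\gamma=1/25$: it is the planar form of the Fock space inequality proved in \cite{OAI}.

\subsection{Local observables}
Let $\cA_l$ be the algebra generated by the $c_j^\#$ with $j<l$. We call $A$ a {\em local observable}, and write $A\in\cS$, if
\[
\|A\|_p\equiv\|A\|+\sup_{l\geq1}l^p\dist(A,\cA_l)<\infty\qquad\text{for all }p .
\]
These norms make $\cS$ a Fr\'echet $*$-algebra. An operator is {\em neutral} if it preserves the particle number.

\begin{lemma}\label{Lem:loc}
For each $p$ there are $C,q$ such that the following hold for $A,B\in\cS$.

(a) $\|\tau_wA\|_p\leq C\jb w^q\|A\|_q$ and $\|\ee^{\ii tH}A\ee^{-\ii tH}\|_p\leq C\jb t^q\|A\|_q$.

(b) If $A$ is neutral, then $\|[A,\tau_wB]\|_p\leq C\jb w^{-p}\|A\|_q\|B\|_q$.

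(c) If a one-body operator $T$ obeys $\|Te_j\|+\|T^*e_j\|\leq\eta\jb j^p$ for all $j$, then $\|[\sum_iT_i,A]\|\leq C\eta\|A\|_q$. Commutation with $\sum_iz_i^a\partial_i^b$ is continuous on $\cS$.

(d) $\|\{\ee^{\ii tH}c(w)\ee^{-\ii tH},c(w')^\#\}\|\leq C\ee^{C|t|-|w-w'|}$.
\end{lemma}
(See Appendix~\ref{app:loc}.)

By (b), $\ad H$ is continuous on $\cS$. By (a) and Fourier inversion, so is $f(\ad H)$ whenever $f$ and all its derivatives are integrable. Choose a smooth, even, real $f_0$ supported in $(-\gamma,\gamma)$ with $f_0(0)=1$. Choose a smooth $f_+$ with $f_+(E)=0$ for $E\leq\gamma/2$ and $f_+(E)=E^{-2}$ for $E\geq\gamma$. Set $\tilde A\equiv f_0(\ad H)A$ and $A^\circ\equiv f_+(\ad H)[H,A]$. Both operations commute with translations and rotations, and \eqref{gap} gives
\begin{equation}\label{filter}
\tilde AP=P\tilde A=PAP,\qquad A^\circ P=H^{-1}(1-P)AP,\qquad PA^\circ=0 .
\end{equation}

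Let $\cB$ be the space of neutral $A\in\cS$ that map $\cZ$ into itself. It contains $\tilde A$ for every neutral $A\in\cS$. It is invariant under $\tau_w$ and under the derivations
\[
\delta_j\equiv\ad p_j\quad(j\geq1),\qquad\bar\delta\equiv\ad p_1^* .
\]
The $\delta_j$ commute with each other. On neutral observables, and for real $x$,
\begin{equation}\label{deltatau}
[\delta_1,\bar\delta]=0,\qquad\frac{d}{dx}\tau_x=\tau_x(\delta_1-\bar\delta),\qquad\delta_k\tau_x=\tau_x\sum_{j\geq1}\binom kjx^{k-j}\delta_j .
\end{equation}

\section{Main result}\label{sec:Main}

\subsection{Prerequisites}\label{subsec:pre}
Let $[\alpha_k,\alpha_l]=k\delta_{k+l,0}$ and $\alpha_k^\dag=\alpha_{-k}$. For $Q\in\mathbb Z$, let $\cF_Q$ be the boson Fock space with vacuum $|Q\rangle$ and $\alpha_0=\nu Q$. In \cite{AL}, $\alpha_k$ is called $\hat\rho_k$ for $k\neq0$, and $\alpha_0$ is called $\mathcal Q$.

A {\em local field of dimension at most $j$} is an expression
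\begin{equation}\label{field}
F(\theta)=\sum_k(F)_k\ee^{\ii k\theta}=\sum_{a=0}^j\frac1{a!}\sum_{k_1,\ldots,k_a\in\mathbb Z}F^{[a]}(k_1,\ldots,k_a)\,\no{\alpha_{k_1}\cdots\alpha_{k_a}}\,\ee^{\ii(k_1+\cdots+k_a)\theta},
\end{equation}
where the {\em vertices} $F^{[a]}$ are symmetric polynomials of degree at most $j-a$. Equivalently, $F$ is a normal ordered polynomial in $J(\theta)$ and its derivatives, with $\partial_\theta^iJ$ counted as having dimension $i+1$. A {\em local integral} is the zero mode $(F)_0$ of a local field, with its vacuum expectation subtracted in each $\cF_Q$.

We use two elementary facts. First, by the commutator formula of the operator product expansion \cite{Kac}, the commutator of a local integral of dimension at most $i$ with a local field of dimension at most $j$ is a local field of dimension at most $i+j-1$.

Second, the local integrals of dimension at most 4 are spanned by four operators, which are listed here with their eigenvalues on $\alpha_{-1}|Q\rangle$:
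\begin{equation}\label{table}
\begin{array}{c|cccc}
&\cL&\cT&\cK\equiv\sum_{k>0}(k^2-1)\alpha_{-k}\alpha_k&\text{integral of }\no{J^4}\\ \hline
\text{dimension}&2&3&4&4\\
\text{level one}&1&2\nu Q&0&12mQ^2
\end{array}
\end{equation}
Such an integral is therefore determined, up to a multiple of $\cK$, by its eigenvalues at level one. Note that $\cC$ is not local, since its vertex is $|k|$.

For given $N$, put $R=\sqrt{mN}$ and $\eps=1/R$. We identify boson states with zero modes by
\begin{equation}
\iota:\ \alpha_{-\lambda_1}\alpha_{-\lambda_2}\cdots|Q\rangle\ \mapsto\ (\nu\eps^{\lambda_1}p_{\lambda_1})(\nu\eps^{\lambda_2}p_{\lambda_2})\cdots\Omega_{N+Q}.
\end{equation}
At each level this is a bijection for large $N$. We set
\begin{equation}\label{hat}
G\equiv\iota^*\iota,\qquad\widehat X\equiv\iota^{-1}PX\iota,\qquad\text{so that}\quad\widehat{X^*}=G^{-1}\widehat X^\dag G .
\end{equation}
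Estimates for operators on $\cF_Q$, or on zero modes, always refer to fixed $Q$ and fixed levels.

\subsection{Collective field representation of local observables}

\begin{theorem}\label{Thm:Main}
For every neutral $A\in\cS$ there are local fields $F_j(x,\theta)$, $j\geq1$, of dimension at most $j$ and without constant terms, with the following properties. They are linear in $A$ and independent of $N$ and $Q$. For every $p$, their coefficients are $O(\jb x^{-p})$ for $x\in\mathbb R$. For all $K$ and $p$, uniformly in $r=R+x\geq0$,
\begin{equation}\label{main}
\widehat{A(r,\theta)}=\omega_N(\tau_rA)+\sum_{j=1}^{K-1}\eps^jF_j(x,\theta)+O(\eps^K\jb x^{-p})\qquad\text{on }\cF_Q .
\end{equation}
All implied constants are bounded by $C\|A\|_q$ for some $q$.
\end{theorem}
(The proof occupies Section~\ref{subsec:proof}.)

In particular $F_1(x,\theta)=f(x)J(\theta)$, which is Wen's hydrodynamic relation between the boson and the displacement of the edge. The higher terms come from the following formula, which we prove along the way. For $A\in\cB$, on every $\cF_Q$,
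\begin{equation}\label{bos}
\widehat{A(R,\theta)}\sim\no{\,\omega_N\Bigl(\tau_R\exp\Bigl(-\nu\sum_{j\geq1}\eps^jJ_j(\theta)\delta_j\Bigr)A\Bigr)},\qquad
J_j(\theta)\equiv\frac1j\sum_k\binom{k-1}{j-1}\alpha_k\ee^{\ii k\theta}.
\end{equation}
Here the exponential is expanded in powers of $\eps$. The $\delta_j$ act on $A$, while the $J_j$ act on $\cF_Q$ and are normal ordered. The field $J_j$ has dimension at most $j$.

\subsection{Proof of Theorem~\ref{Thm:Main}}\label{subsec:proof}
We write $\omega=\omega_N$, $\Omega=\Omega_N$ and $\rho(r)\equiv\omega(\tau_rn)$. The lemmas below are proved for $Q=0$. They apply to any $Q$ on replacing $N$ by $N+Q$, which changes $R$ only by $O(\eps)$. Every estimate involving an observable $A$ holds with a constant of the form $C\|A\|_q$.

\subsubsection{Leading order}

\begin{lemma}\label{Lem:G}
$G=1+O(\eps^2)$.
\end{lemma}
\begin{proof}
Let $T_{ab}\equiv\eps^{a+b}\sum_iz_i^a\partial_i^b$, and let $\Psi$ be a normalized zero mode of level $d$. We first show that
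\begin{equation}\label{leak}
\|(1-P)T_{ab}\Psi\|=O(\eps).
\end{equation}
By \eqref{H} and \eqref{gap},
\[
\gamma\|(1-P)T_{ab}\Psi\|^2\leq2\sum_\ell\int\bigl\|\tau_w([b_{\ell,\ell},\tau_{-w}T_{ab}])\Psi\bigr\|^2dw,\qquad
\tau_{-w}T_{ab}=\eps^{a+b}\sum_i(z_i+w)^a(\partial_i+\bar w)^b .
\]
The terms of degree at most one in $(z_i,\partial_i)$ preserve $\cZ$ and do not contribute. The others give finitely many products $\tau_w(c_ic_j)$, with coefficients $O(\eps^{a+b}\jb w^{a+b-2})$. Since $\Psi$ has degree at most $R^2+d$ in each variable, $\|\tau_w(c_j)\Psi\|$ has Gaussian decay in $|w|-R$ for $|w|>R$. The integral is thus $O(\eps^4R^2)$, which proves \eqref{leak}.

The bound on the degrees also gives $\|T_{ab}\Psi\|=O(\eps^{-2})$. Put $t_{ab}\equiv PT_{ab}P$. Using $T_{ab}^*=T_{ba}$ and \eqref{leak} we obtain
\begin{equation}\label{Winf}
[t_{ab},t_{a'b'}]=\eps^2(ba'-ab')\,t_{a+a'-1,b+b'-1}+O(\eps^2).
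\end{equation}
All these commutators are $O(1)$. Hence $\|t_{ab}\Psi\|^2=\|t_{ba}\Psi\|^2+O(1)$, and induction on the level gives $t_{ab}=O(1)$ for $a\neq b$.

It follows that $[t_{0k},t_{l0}]=\delta_{kl}k^2\eps^2t_{k-1,k-1}+O(\eps^2)$. The operator $\eps^2t_{aa}$ commutes with each $t_{l0}$ up to $O(\eps^2)$, and $\Omega$ is an eigenvector of it. The inner products of the states $t_{\lambda_10}t_{\lambda_20}\cdots\Omega$ can therefore be computed, up to $O(\eps^2)$, as if $[t_{0k},t_{l0}]=\delta_{kl}kv_{k-1}$, where $v_a\equiv(a+1)\eps^2\omega(t_{aa})$.

By \eqref{Winf}, $\omega(t_{a,a+1}t_{b+1,b})=v_{a+b}+O(\eps^2)$. The left side has rank at most one as a matrix in $(a,b)$, because level one is one-dimensional. Thus $v_0v_{a+1}=v_1v_a+O(\eps^2)$. The particle number and angular momentum of $\Omega$ give $v_0=1/m$ and $v_1=1/m+O(\eps^2)$. Hence $v_a=1/m+O(\eps^2)$ for all $a$, which proves the lemma.
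\end{proof}

\subsubsection{Location of the edge}

\begin{lemma}\label{Lem:scalar}
(a) Let $Y_k$, $k\geq1$, be neutral operators on $\cZ$ that raise the level by $k$ and obey $\widehat Y_k=\alpha_{-k}+o(1)$. Let $X$ be neutral and commute with $P$. If $\|[Y_k,X]\|+\|[Y_k,X^*]\|=O(\eta)$ for each $k$, then $\widehat X=\omega(X)+O(\eta)$.

(b) For neutral $A\in\cS$, $\widehat A\simeq\omega(A)$.
\end{lemma}
\begin{proof}
(a) By Lemma~\ref{Lem:G}, the states $Y_\lambda\Omega\equiv Y_{\lambda_1}Y_{\lambda_2}\cdots\Omega$ form a uniformly well-conditioned basis of each level. Let $X_l$ be the Fourier component of $X$ that lowers $L$ by $l$. It obeys the same commutator bounds as $X$. For $l\geq0$,
\[
X_lY_\lambda\Omega=Y_\lambda X_l\Omega+O(\eta)=\delta_{l0}\,\omega(X)Y_\lambda\Omega+O(\eta).
\]
For $l<0$, apply this to $X^*$ and take adjoints.

(b) Let $p_k'$ be the part of $p_k=\sum_j\sqrt{(j+k)!/j!}\,c_{j+k}^*c_j$ with $j<\sqrt R$. Then $\eps^k\|p_k'\|=O(\eps^{1/4})$. By Lemma~\ref{Lem:loc}(c), $\|[p_k-p_k',B]\|\simeq0$ for $B\in\cS$. Apply (a) with $Y_k=\nu\eps^kP(p_k-p_k')P$ and $X=\tilde A$.
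\end{proof}

\begin{lemma}\label{Lem:edge}
For neutral $A\in\cS$ and every $p$, $\partial_r\omega(\tau_rA)=O(\jb{r-R}^{-p})$ for $r\geq0$. There is $r_0=R+O(1)$ with $|\rho'(r_0)|\geq c$ and $\rho(r_0)\geq c$.
\end{lemma}
\begin{proof}
We replace $A$ by $\tilde A$ and put $g_A(r)\equiv\omega([\tau_rA,p_1])=\langle\Omega,A_1(r)p_1\Omega\rangle$. By \eqref{deltatau}, $\partial_r\omega(\tau_rA)=-g_A-\overline{g_{A^*}}$. Since $[p_1,\tau_wn]=\partial_{\bar w}\tau_wn$, we have $g_n=-\rho'/2$.

Level one is spanned by $p_1\Omega$, and $A_1(r)\Omega=0$. Therefore
\[
\frac{g_A(r)g_n(r')}N=\omega([A_1(r),\tilde n_{-1}(r')])=\int_{-\pi}^\pi(\ee^{-\ii\theta}-1)\,\omega([A(r,\theta),\tau_{r'}\tilde n])\frac{d\theta}{2\pi}.
\]
The term $-1$ could be inserted because $\Omega$ is an eigenvector of $A_0(r)$ and of $\tilde n_0(r')$. We now use Lemma~\ref{Lem:loc}(b) and $|r\ee^{\ii\theta}-r'|^2=(r-r')^2+4rr'\sin^2(\theta/2)$. They bound the integral by $C\jb{r-r'}^{-p}/(rr')$. The functions $h_A(r)\equiv\eps rg_A(r)$ thus obey
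\begin{equation}\label{rankone}
|h_A(r)h_n(r')|\leq C\jb{r-r'}^{-p}\qquad\text{for every }p .
\end{equation}

Let $\mu\equiv\max|h_n|=|h_n(r_0)|$. By \eqref{rankone}, $\mu\leq C$ and
\[
|h_n(r)|\leq\min\bigl(\mu,C\mu^{-1}\jb{r-r_0}^{-20}\bigr)\leq C\mu^{1/2}\jb{r-r_0}^{-5}.
\]
We have $\int\rho\,dw=N$ and $\int|w|^2\rho\,dw=\frac m2N(N-1)+N$. After a partial integration, these give
\[
\int_0^\infty rh_n\,dr=\frac R{2m},\qquad\int_0^\infty(r^2-R^2)\,rh_n\,dr=O(R).
\]
Hence $R|r_0^2-R^2|\leq CR+C\jb{r_0}^2$, so $r_0=R+O(1)$. The first identity then forces $\mu\geq c$, that is, $|\rho'(r_0)|\geq c$. Since $\rho\geq0$ and $\rho''$ is uniformly bounded, also $\rho(r_0)\geq c$.

Finally, \eqref{rankone} with $r'=r_0$ gives the bound on $g_A(r)$ for $r\geq1$, because $R/r\leq\jb{r-R}$ there. For $r\leq1$, $g_A(r)\simeq0$ by Lemma~\ref{Lem:scalar}(b).
\end{proof}

\subsubsection{The electron operator}
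Define $\psi_k$ by $c(R\ee^{\ii\theta})=\ee^{\ii R^2\theta}\sum_k\psi_k\ee^{\ii k\theta}$. It is a multiple of $c_{R^2+k}$. Up to a factor, $c(w)$ sets one variable of a wave function equal to $w$. Thus, for some number $a_N\neq0$,
\begin{equation}\label{vertex}
\sum_{k\geq0}u^k\psi_{-k}\Omega_{N+1}=a_N\prod_{i=1}^N(1-u\eps z_i)^m\,\Omega_N .
\end{equation}

\begin{lemma}\label{Lem:a}
$|a_N|\geq\eps^C$ for some $C$ and all large $N$.
\end{lemma}
\begin{proof}
For $|s|\leq\pi R$ and $w=R\ee^{\ii\eps s}$, let
\[
\phi(s)\equiv\ee^{-\ii Rs}\,\omega_{N+1}\bigl(c(w)Pc(R)^*+c(R)^*c(w)\bigr).
\]
Average $\omega_{N+1}(\{\ee^{\ii tH}c(w)\ee^{-\ii tH},c(R)^*\})$ over $t$ with a centered Gaussian of variance $T^2$. By \eqref{gap}, the result is $\ee^{\ii Rs}\phi(s)+O(\ee^{-\gamma^2T^2/2})$. By Lemma~\ref{Lem:loc}(d), it is $O(\ee^{C^2T^2/2-|w-R|})$. The choice $T^2=|w-R|/C^2$ gives $|\phi(s)|\leq C\ee^{-c|s|}$.

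The functions $\Phi_N(y)\equiv\int\phi(s)\ee^{-\ii ys}ds/2\pi$ are therefore analytic and uniformly bounded in a fixed strip. For integer $k$,
\[
\Phi_N(\eps k)=R\bigl(\|P\psi_k^*\Omega_{N+1}\|^2+\|\psi_k\Omega_{N+1}\|^2\bigr).
\]
For $k\leq0$ the first term vanishes, since the angular momentum is too low for a zero mode. By \eqref{vertex} and Lemma~\ref{Lem:G}, $\Phi_N(\eps k)=O(R|a_N|^2)$ for fixed $k\leq0$.

Suppose the lemma is false. Then $a_N\simeq0$ along a subsequence. Taking finite differences, all derivatives of $\Phi_N$ at $0$ tend to zero along it. By Montel's theorem, $\Phi_N\to0$ locally uniformly. For $|k|\leq BR$ with $B$ fixed, the Poisson weight $\ee^{-R^2}R^{2j}/j!$ with $j=R^2+k$ is of order $1/R$. So $\omega_{N+1}(c_j^*c_j)\to0$ uniformly for $|j-R^2|\leq BR$, for every $B$.

The density of $\Omega_{N+1}$ at radius $r$ is the average of these occupation numbers over a Poisson distribution of mean $r^2$. It would thus tend to zero whenever $r=R+O(1)$. This contradicts Lemma~\ref{Lem:edge}.
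\end{proof}

\subsubsection{The boson annihilation operators}
For $k\geq1$, let $T^{(k)}$ be the one-body operator that maps $z^j$ to $z^{j-k}$ if $j\geq k$, and to $0$ otherwise. Set $q_k\equiv\sum_iT^{(k)}_i$. This is $\sum_iz_i^{-k}$ with the poles removed. It fails to preserve $\cZ$ only near the origin: there is a neutral $X_k\in\cS$ with
\begin{equation}\label{qleak}
(1-P)q_kP=X_kP,\qquad PX_k=0 .
\end{equation}
Near the edge it can be Taylor expanded: for neutral $A\in\cS$, in operator norm,
\begin{equation}\label{qTaylor}
[R^kq_k,\tau_RA]\sim\sum_{j\geq1}\binom{-k}j\eps^j\,\tau_R\delta_jA .
\end{equation}
(Both statements are verified in Appendix~\ref{app:q}.)

\begin{lemma}\label{Lem:q}
$\nu R^k\,\widehat q_k\simeq\alpha_k$ for all $k\geq1$.
\end{lemma}
\begin{proof}
Since $p_l$ preserves $\cZ$, \eqref{qleak} gives
\[
[Pq_kP,p_l]P=P\bigl([q_k,p_l]+[p_l,X_k]\bigr)P .
\]
The operator in parentheses lies in $\cS$, because $[T^{(k)},z^l]$ involves only finitely many orbitals. By Lemma~\ref{Lem:scalar}(b) it acts as a scalar $\kappa_k\delta_{kl}$, up to negligible errors. As $Pq_k\Omega=0$, we get $Pq_k\simeq\kappa_k\,\partial/\partial p_k$ on the states $f(p_1,p_2,\ldots)\Omega$. It remains to show that $\kappa_k\simeq k/m$.

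One checks on monomials that $[p_1^*,q_k]=-kq_{k+1}$. Applying this to $p_{k+1}\Omega$ gives $(k+1)\kappa_k\simeq k\kappa_{k+1}$.

Similarly, $[\psi_{-1},q_1]=\eps\psi_0$. We take the matrix element of this identity between $\Omega_N$ and $\Omega_{N+1}$. By \eqref{qleak} and Lemma~\ref{Lem:loc}(b),
\[
\langle\Omega_N,\psi_{-1}q_1\Omega_{N+1}\rangle=\langle\Omega_N,[\psi_{-1},X_1]\Omega_{N+1}\rangle\simeq0 .
\]
By \eqref{vertex}, the remaining terms give $m\eps a_N\kappa_1\simeq\eps a_N$. Lemma~\ref{Lem:a} now yields $\kappa_1\simeq1/m$.
\end{proof}

\subsubsection{Proof of \eqref{bos}}
For $A\in\cB$ and all $k\neq0$, we have on each $\cF_Q$
\begin{equation}\label{comm}
[\alpha_k,\widehat{\tau_RA}]\sim\nu\sum_{j\geq1}\binom{-k}j\eps^j\,\widehat{\tau_R\delta_jA}.
\end{equation}
For $k<0$ this is \eqref{deltatau}. For $k>0$, apply Lemma~\ref{Lem:q} and \eqref{qTaylor} to $\tilde A$. This observable commutes with $P$, and on $\cZ$ we have $\tilde A=A$ and $\delta_j\tilde A=\delta_jA$.

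By rotation covariance it is enough to prove \eqref{bos} for $\theta=0$. Since $[\alpha_k,J_j(0)]=-\binom{-k}j$, its right side also satisfies \eqref{comm}. These relations reduce every matrix element to vacuum expectations, so we only need to compare the latter. They agree for $Q=0$. For other $Q$ we use the following formula, valid for $A\in\cB$ and $|r-R|\leq1$:
\begin{equation}\label{shift}
\omega_{N+1}(\tau_rA)\sim\omega_N\Bigl(\tau_r\exp\Bigl(m\sum_{j\geq1}\frac{(-1)^j}{jr^j}\delta_j\Bigr)A\Bigr).
\end{equation}
The zero mode of $J_j$ is $(-1)^{j-1}\nu Q/j$, and the $\delta_j$ commute. Iterating or inverting \eqref{shift} at fixed $r$ thus gives exactly the vacuum expectation of \eqref{bos} in $\cF_Q$.

To prove \eqref{shift}, put $g(k)\equiv\langle\Omega_N,[\psi_{-k},\tau_rA]\Omega_{N+1}\rangle$. By Lemma~\ref{Lem:loc}(b), this is a Fourier coefficient of a function of $\theta\in[-\pi,\pi]$ that is $O(\jb{R\theta}^{-p})$ for every $p$. Since $|1-\ee^{\ii\theta}R/r|\leq C\eps\jb{R\theta}$,
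\begin{equation}\label{diff}
\sum_{k=0}^K\binom Kk(-R/r)^kg(k)=O(\eps^K).
\end{equation}
Because $(\tau_rA)\Omega_{N+1}$ is a zero mode, for $k\geq0$
\[
g(k)=\delta_{k0}\,a_N\,\omega_{N+1}(\tau_rA)-\langle\Omega_N,(\tau_rA)\psi_{-k}\Omega_{N+1}\rangle .
\]
Let $\Gamma\equiv\prod_i(1-uz_i/r)^m$, a formal power series in $u$. The vector $\Omega_N$ is orthogonal to $p_l\cZ$ for $l\geq1$. So \eqref{vertex} and \eqref{deltatau} give
\[
\sum_{k\geq0}\Bigl(\frac{uR}r\Bigr)^k\langle\Omega_N,(\tau_rA)\psi_{-k}\Omega_{N+1}\rangle
=a_N\,\omega_N\bigl(\Gamma^{-1}(\tau_rA)\Gamma\bigr)
=a_N\,\omega_N\Bigl(\tau_r\exp\Bigl(m\sum_{j\geq1}\frac{y^j}{jr^j}\delta_j\Bigr)A\Bigr)
\]
with $y=u/(1-u)$. The functional $\sum_kf_ku^k\mapsto\sum_{k\leq K}(-1)^k\binom Kkf_k$ sends $y^j$ to $(-1)^j$ for $j\leq K$, and to $0$ for $j>K$. Thus \eqref{diff} is \eqref{shift}, truncated at order $K$, with error $O(\eps^K/|a_N|)$. As $K$ is arbitrary, Lemma~\ref{Lem:a} completes the proof of \eqref{shift} and of \eqref{bos}.

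\subsubsection{Dependence on $N$}
Let $\omega^N\equiv\omega_N\circ\tau_R$. We claim that there are continuous linear functionals $\omega^{(i)}$ on $\cB$, independent of $N$, such that
\begin{equation}\label{limit}
\omega^N\sim\sum_{i\geq0}\eps^i\omega^{(i)} .
\end{equation}
For $A\in\cB$,
\[
\omega^N(\bar\delta A)=\langle p_1\Omega,(\tau_RA)\Omega\rangle=(R/\nu)\,\langle0|[\alpha_1,\widehat{\tau_RA}]|0\rangle .
\]
With $D\equiv\delta_1+\bar\delta$, \eqref{comm} therefore gives
\begin{equation}\label{Ward}
\omega^N\bigl((D-\eps\delta_2)A\bigr)=O(\eps^2).
\end{equation}
Adding one particle increases the radius by $\sqrt{R^2+m}-R=m\eps/2+O(\eps^3)$. We Taylor expand this translation using \eqref{deltatau}, and then apply \eqref{shift}. The result is an expansion of $\omega^{N+1}$ in terms of $\omega^N$ composed with fixed polynomials in $\bar\delta$ and the $\delta_j$. It begins with
\[
\omega^{N+1}=\omega^N\circ\Bigl(1-\frac{m\eps}2(D-\eps\delta_2)+\frac{m^2\eps^2}8D^2\Bigr)+O(\eps^3).
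\]
By \eqref{Ward}, both correction terms are $O(\eps^3)$, and \eqref{comm} expands them to all orders. Hence
\[
\omega^{N+1}-\omega^N\sim\sum_{j\geq3}\eps^j\,\omega^N\circ E_j
\]
with $N$-independent continuous operators $E_j$ on $\cB$. Since $\eps^3=(mN)^{-3/2}$ is summable, $\omega^N=\omega^{(0)}+O(\eps)$. Inserting this on the right and summing again gains one order. Repeating the argument proves \eqref{limit}.

\subsubsection{Conclusion}
We replace $A$ by $\tilde A$ and apply \eqref{bos} to $\tau_xA$. The coefficients of the non-constant terms are the functions
\[
f_N(x)\equiv\omega^N(\delta_{j_1}\cdots\delta_{j_a}\tau_xA),\qquad a\geq1 .
\]
By \eqref{limit} and Lemma~\ref{Lem:loc}(a), $f_N(x)=\sum_{i<K}\eps^if^{(i)}(x)+O(\eps^K\jb x^q)$, with $q$ depending on $K$. This defines the $F_j$ and gives \eqref{main} with the weaker remainder $O(\eps^K\jb x^q)$.

We next prove the decay of the coefficients. By \eqref{deltatau}, $f_N(x)$ is a combination of terms $\omega(\tau_r\delta_jB)$ with $B\in\cB$, with coefficients polynomial in $x$. At $r=0$ such a term equals $-\omega(Bp_j)\simeq0$, by Lemma~\ref{Lem:scalar}(b). As $r\to\infty$ it tends to the expectation of $\delta_jB$ in the empty state, which is $0$. Lemma~\ref{Lem:edge} thus gives $f_N(x)=O(\jb x^{-p})$ for $x\geq-R$ and every $p$. Now
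\[
|f^{(i)}(x)|\leq\eps^{-i}\Bigl(|f_N(x)|+\sum_{i'<i}|f^{(i')}(x)|\Bigr)+C\eps\jb x^q .
\]
Choose $N$ so that $\eps$ is comparable to a large negative power of $\jb x$. Induction on $i$ then shows that each $f^{(i)}$ decays rapidly.

It remains to improve the remainder. Fix $K$ and $p$, and use the weak form of \eqref{main} at order $K+p+1$. For a small $\beta>0$, its remainder is $O(\eps^{K+p})$ when $|x|\leq R^\beta$. Together with the decay of the $F_j$, this proves \eqref{main} in that region.

For $|x|\geq R^\beta$ we use the operators $Y_k\equiv-2R\,\tilde n_{-k}(r_0)/(\nu\rho'(r_0))$. By \eqref{bos} and Lemma~\ref{Lem:edge}, $\widehat Y_k=\alpha_{-k}+O(\eps)$. Lemmas~\ref{Lem:scalar}(a) and~\ref{Lem:loc}(b) then give
\[
\widehat{A(r,\theta)}=\omega_{N+Q}(\tau_rA)+O(\jb x^{-p'})\qquad\text{for every }p',
\]
where powers of $R$ were absorbed using $R\leq|x|^{1/\beta}$. The difference $\omega_{N+Q}(\tau_rA)-\omega_N(\tau_rA)$ is $O(\eps^{K+p})$ at $x=-R^\beta$ and tends to $0$ as $r\to\infty$. Its derivative decays rapidly in $x$, by Lemma~\ref{Lem:edge}. So it is $O(\eps^K\jb x^{-p})$ for $|x|\geq R^\beta$, as are the terms $\eps^jF_j$. \QED

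\section{Edge state inner products}\label{sec:Gram}

\subsection{The boundary action}
The following is the conjecture of \cite{DRR} for the Laughlin state, with the ground state normalized in each charge sector. The form of the first terms was predicted in \cite{FBS1}.

\begin{theorem}\label{Thm:Gram}
There are a constant $\sigma$ and local integrals $S_j$ of dimension at most $j$, all independent of $N$ and $Q$, such that
\begin{equation}\label{logG}
\log G\sim\frac\nu2\eps^2\,\cT+\sigma\eps^3\,\cK+\sum_{j\geq5}\eps^{j-1}S_j .
\end{equation}
\end{theorem}

\subsection{Proof of Theorem~\ref{Thm:Gram}}

\begin{lemma}\label{Lem:inner}
Let $Y$ preserve each level of each $\cF_Q$ and annihilate the vacua. Suppose that $[\alpha_k,Y]=(F)_k$ for all $k\neq0$, with $F$ a local field of dimension at most $j$. Then $Y$ is a local integral of dimension at most $j$.
\end{lemma}
\begin{proof}
On $\cF_0$, expand $Y$ in normal ordered monomials as in \eqref{field}. Its vertices are symmetric functions of non-zero integers with sum zero. The hypothesis says that
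\[
Y^{[a+1]}(k_0,\ldots,k_a)=-F^{[a]}(k_1,\ldots,k_a)/k_0 .
\]
This is a symmetric rational function on the hyperplane $\sum_ik_i=0$. For $a\geq2$, symmetry excludes the pole at $k_0=0$, since there is no pole at $k_1=0$. For $a=1$, symmetry says that $F^{[1]}$ is odd. So $Y^{[a+1]}$ is always a polynomial, of degree at most $j-a-1$.

Let $I$ be the local integral with these vertices. Then $[\alpha_k,I]$ is the $k$-th mode of a local field. Its vertices with $a\geq1$ agree with those of $F$ at generic integer points, and hence identically. So $Y-I$ commutes with all $\alpha_k$ on every $\cF_Q$ and annihilates the vacua. Thus $Y=I$.
\end{proof}

For $k\geq1$, computing matrix elements shows that $p_k=\int_0^\infty r^kn_{-k}(r)\,2r\,dr$ and $q_k=\int_0^\infty r^{-k}n_k(r)\,2r\,dr$. We take adjoints and use \eqref{hat} and Lemma~\ref{Lem:q}. For all $k\neq0$ this gives
\[
G^{-1}\alpha_kG\simeq\nu\int_0^\infty(\eps r)^k\,\widehat{n_k(r)}\,2r\,dr .
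\]
The part $r\leq1$ is negligible by Lemma~\ref{Lem:scalar}(b), since $\int_0^1r^{k+1}n_k(r)\,dr\in\cS$. In the rest we insert \eqref{main} and expand $(\eps r)^{k+1}=\sum_i\binom{k+1}i\eps^ix^i$. Multiplying the $k$-th mode of a field by a polynomial in $k$ of degree $i$ raises its dimension by at most $i$. Therefore
\begin{equation}\label{AdG}
G^{-1}\alpha_kG\sim\sum_{j\geq1}\eps^{j-1}(F_j')_k\qquad(k\neq0),
\end{equation}
with local fields $F_j'$ of dimension at most $j$ that are independent of $N$, $Q$ and $k$.

Suppose we have found $S=\sum_{j=2}^K\eps^{j-1}S_j$ such that $U\equiv G\ee^{-S}=1+O(\eps^K)$. By Lemma~\ref{Lem:G} we can start with $K=2$ and $S=0$. The commutator rule in Section~\ref{subsec:pre} shows that $U^{-1}\alpha_kU=\ee^SG^{-1}\alpha_kG\ee^{-S}$ again has an expansion of the form \eqref{AdG}. Thus
\[
[\alpha_k,U]=\eps^K(F)_k+O(\eps^{K+1}),
\]
with $F$ of dimension at most $K+1$. These commutators and $U|Q\rangle=|Q\rangle$ determine $U$. So $U=1+\eps^KY+O(\eps^{K+1})$ with $Y$ as in Lemma~\ref{Lem:inner}. Setting $S_{K+1}\equiv Y$ completes the induction.

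At level one, $G=m\eps^2(N+Q)=1+m\eps^2Q$. By \eqref{table}, $S_3=\frac\nu2\cT$ and $S_4$ is a multiple of $\cK$. \QED

\section{Edge Hamiltonians}\label{sec:Ham}
The map $\iota G^{-1/2}$ is unitary at each level. For a neutral, rotation invariant perturbation $V$, we define the {\em edge Hamiltonian} on $\cF_Q$ by
\[
V\eff\equiv G^{1/2}\,\widehat V\,G^{-1/2}-\omega_{N+Q}(V).
\]
It is unitarily equivalent to $PVP-\omega_{N+Q}(V)$. Its eigenvalues give the edge excitation energies of $H+gV$ to first order in $g$.

\subsection{Traps and short range interactions}
Let $v$ be a smooth, polynomially bounded function on $[0,\infty)$. Part (a) below is the locality conjecture of \cite{FBS2}.

\begin{theorem}\label{Thm:Local}
(a) Let $A\in\cS$ be neutral and annihilate the empty state, and let $V=\int v(\eps^2r^2)A(r,\theta)\,dw$ with $w=r\ee^{\ii\theta}$. Then
\begin{equation}\label{Veff}
V\eff\sim\sum_{j\geq2}\eps^{j-1}I_j,
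\end{equation}
where the $I_j$ are local integrals of dimension at most $j$, independent of $N$ and $Q$.

(b) For the quartic trap $M\equiv\sum_i(|z_i|^2-R^2)^2$ there is a constant $\kappa$ such that
\begin{equation}\label{Meff}
M\eff=\nu\cT+(4-2m)\cL+\kappa\eps\,\cK+O(\eps^2).
\end{equation}
For a general trap $V=\sum_iv(\eps^2|z_i|^2)$,
\[
V\eff=\bigl(v'(1)\eps^2+O(\eps^4)\bigr)\cL+\tfrac12v''(1)\eps^4\,\nu\cT+O(\eps^5).
\]

(c) For a bounded, radial, rapidly decaying pair potential $U$, the edge Hamiltonian of $\sum_{i<j}U(z_i-z_j)$ is $\kappa_U\eps^3\cK+O(\eps^4)$ for some constant $\kappa_U$.
\end{theorem}
(See Section~\ref{subsec:pLocal} for the proof.)

The operator $\cT$ is diagonalized by the Schur functions with power sums $\alpha_{-k}$. It is the case $\nu=1$ of \eqref{H3}. The eigenvalues of $M\eff$ therefore converge to
\[
\sqrt m\sum_j\lambda_j(\lambda_j+1-2j)+(2mQ+4-2m)|\lambda| ,
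\]
where $\lambda$ runs over all partitions. At level two the splitting is $4\sqrt m$. A Benjamin-Ono Hamiltonian $\nu\cT+b\,\cC$ gives the splitting $2\sqrt{4m+b^2}$ instead. A term $b\,\cC$ with $b\neq0$ is thus excluded by the spectrum itself, whatever identification of states is used. By (c), short range interactions cannot produce such a term either.

\subsection{Long range interactions and the deformed CS model}
For $0<s\leq2$ define
\[
W_s\equiv\sum_{i<j}(1+|z_i-z_j|^2)^{-s/2},\qquad u_k(s)\equiv\int_{-\pi}^\pi\frac{\cos k\theta-1}{|2\sin(\theta/2)|^s}\frac{d\theta}{2\pi}.
\]

\begin{theorem}\label{Thm:Long}
\begin{equation}\label{Weff}
W_s\eff=\frac{\eps^s}m\sum_{k>0}\bigl(u_k(s)-u_1(s)\bigr)\alpha_{-k}\alpha_k+O(\eps^{s+1}\log R).
\end{equation}
\end{theorem}
(See Section~\ref{subsec:pLong} for the proof.)

In the Coulomb case, $u_k(1)=-\frac2\pi\sum_{j=1}^k(2j-1)^{-1}$. This is the logarithmic edge magnetoplasmon dispersion known from semiclassical arguments; see e.g.\ \cite{GPS}. In the inverse-square case, $u_k(2)=-k/2$. Adding \eqref{Meff} and \eqref{Weff} gives the following.

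\begin{cor}\label{Cor:CS}
For every real $g$,
\[
(M+2gR^2W_2)\eff=\nu\cT-\frac gm\,\cC+\Bigl(4-2m+\frac gm\Bigr)\cL+O(\eps\log R).
\]
The limit equals $\cH^{\nu,3}$ up to a multiple of $\cL$ if and only if $g=m(m-1)$. In that case it is $\cH^{\nu,3}+(3-m)\cL$.
\end{cor}

On the circle $z_j=R\ee^{\ii\theta_j}$ one has $2R^2/|z_i-z_j|^2=1/(2\sin^2\frac12(\theta_i-\theta_j))$. So $g=m(m-1)$ is precisely the coefficient of the potential in the CS model at coupling $m$.

For $m=3$ we obtain \eqref{intro3}. The excitation energies of that two-dimensional Hamiltonian converge to the CS values
\[
\sum_j\lambda_j\bigl(\lambda_j+m(2Q+1-2j)\bigr),
\]
which belong to the Jack functions with parameter $1/m$ \cite{AMOS}. If $\psi\in\cF_Q$ is an eigenstate of $\cH^{\nu,3}$ of definite level, then $\iota\psi$ is an eigenstate of the projected Hamiltonian up to an error $O(N^{-1/2}\log N)$. This applies to every non-zero super Jack state of \cite[Proposition~4.1]{AL} whose total charge is an integer number of electrons.

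\subsection{Proof of Theorem~\ref{Thm:Local}}\label{subsec:pLocal}
(a) We have $V=\int_0^\infty v(\eps^2r^2)A_0(r)\,2r\,dr$. Insert \eqref{main}, write $r=R(1+\eps x)$, and Taylor expand $v$ at $1$. The decay in $x$ justifies integrating term by term. This gives an expansion of the form \eqref{Veff} for $\widehat V-\omega_{N+Q}(V)$. Conjugation by $G^{1/2}$ preserves this form, by Theorem~\ref{Thm:Gram} and the commutator rule. We note that, if $v$ vanishes to order $i$ at $1$, the whole series gains a factor $\eps^i$.

(b) Taking $v(t)=(t-1)^2$ and $A=n$ gives $M\eff=\eps^{-1}I_2+I_3+\eps I_4+O(\eps^2)$. Put $N'=N+Q$. The eigenvalue of $M\eff$ at level one is
\[
\frac1{N'}\,\omega_{N'}\bigl([p_1^*,[M,p_1]]\bigr)=\frac1{N'}\,\omega_{N'}\Bigl(\sum_i(4|z_i|^2-2R^2)\Bigr)=2mQ+4-2m,
\]
because the double commutator acts on a potential as $\partial\bar\partial$. Now \eqref{Meff} follows from \eqref{table}.

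For general $v$, subtract the Taylor polynomial of degree two at $1$. Its linear part gives $v'(1)\eps^2\cL$, since $\sum_i|z_i|^2$ acts as $L+N'$. Its quadratic part is $\frac12v''(1)\eps^4M$. The remainder vanishes to third order and contributes $\eps^4I_2+O(\eps^5)$, with $I_2$ a multiple of $\cL$.

(c) Use (a) with $v=1$ and $A=\frac12\int U(w)\,c_0^*c(w)^*c(w)c_0\,dw$. The interaction commutes with $p_1$, so its edge Hamiltonian vanishes at level one for all $Q$. The claim follows from \eqref{table}. \QED

\subsection{Proof of Theorem~\ref{Thm:Long}}\label{subsec:pLong}
Let $U(z)\equiv(1+|z|^2)^{-s/2}$. Call an operator {\em harmless} if, on each $\cF_Q$, it equals a scalar plus
\[
b_2\cL+b_3\cT+O(\eps^{s+1}\log R),
\]
where $b_2$ and $b_3$ may depend on $N$ but not on $Q$. Theorem~\ref{Thm:Main} with $K=4$ gives the following criterion. If $A^r$ is a family of neutral observables with all norms $\|A^r\|_p=O(R^{2-s}\log R)$, uniformly in $r$, then $\int A^r(r,\theta)\,dw$ acts harmlessly.

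We first replace the density by $\tilde n$. We have
\[
c(w)^*c(w')^*c(w')c(w)=(\tau_wn)(\tau_{w'}n)-\{c(w),c(w')^*\}\,c(w)^*c(w').
\]
With $n^+\equiv[H,n]^\circ$, \eqref{filter} gives
\[
P(\tau_wn)(\tau_{w'}n)P=(\tau_w\tilde n)(\tau_{w'}\tilde n)P+P[\tau_wn,\tau_{w'}n^+]P .
\]
Both correction terms are translates by $w$ of elements of $\cS$ that decay rapidly in $w'-w$. They therefore act harmlessly after integration against $U(w-w')$.

Write $U(r\ee^{\ii\theta}-r')=\sum_kU_k(r,r')\ee^{\ii k\theta}$ and $d\mu=2r\,dr$. Expanding in powers of $\cos\theta$ shows that $U_k=U_{-k}\geq0$, and so $\sum_k|U_k|\leq1$. Up to harmless terms, $W_s$ acts as
\[
\frac12\iint\sum_kU_k(r,r')\,\tilde n_{-k}(r)\,\tilde n_k(r')\,d\mu\,d\mu' .
\]
In the terms with $k<0$ we exchange the two factors. The commutators add up to an integral of $[\tau_w\tilde n,\tau_{w'}\tilde n]$ against a bounded, rotation invariant kernel. This is harmless by Lemma~\ref{Lem:loc}(b). After the exchange, only finitely many $k$ contribute at each level.

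Put $\widehat{n_k(r)}=\delta_{k0}\rho(r)+\xi_k$, and let primes refer to $r'$. Up to a scalar, we are left with
\begin{multline}\label{three}
\int V_{\rm H}(r)\,\xi_0\,d\mu
+\frac12\iint U_0\Bigl(\xi_0\xi_0'+\sum_{k>0}(\xi_{-k}\xi_k'+\xi_{-k}'\xi_k)\Bigr)d\mu\,d\mu'\\
+\iint\sum_{k>0}(U_k-U_0)\,\xi_{-k}\xi_k'\,d\mu\,d\mu',
\end{multline}
where $V_{\rm H}(r)\equiv\int U_0(r,r')\rho(r')\,d\mu'$. Since $0\leq\rho\leq1$ and $\int\rho\,d\mu=N$, we have $V_{\rm H}=O(R^{2-s}\log R)$. So the first term is harmless.

By Theorem~\ref{Thm:Main},
\[
\xi_k=\eps f(x)\alpha_k+\eps^2(F_2(x))_k+O(\eps^3\jb x^{-p}).
\]
The identity $\int\xi_0\,d\mu=Q$ fixes $\int f\,dx=1/(2\nu)$. By the decay in $x$, we may restrict the last two terms of \eqref{three} to $|x|,|x'|\leq R/2$.

In that region $U_0=O(\eps^{s-1})$. This is trivial for $s\leq1$, and for $1<s\leq2$ it follows from $U_0=O(\eps)$. Consider the bracket in the second term of \eqref{three}. Its contributions of order $\eps^2$ and $\eps^3$ are zero modes of $\no{J^2}$ and $\no{JF_2}$, which have dimension at most 3. The rest contributes $O(R^2\eps^{s-1}\eps^4)=O(\eps^{s+1})$. So the second term is harmless as well.

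For the third term we use
\[
U_k-U_0=\int_{-\pi}^\pi\frac{\cos k\theta-1}{\bigl(1+(r-r')^2+4rr'\sin^2(\theta/2)\bigr)^{s/2}}\frac{d\theta}{2\pi}
=\eps^s\bigl(u_k(s)+O(\eps\jb x\jb{x'})\bigr).
\]
The error bound follows from $\int_0^\pi\theta^{2-s}\min(1,\eta^2/\theta^2)\,d\theta\leq C\eta$, with $\eta^2=(1+(r-r')^2)/(rr')$. The third term is therefore $m^{-1}\eps^s\sum_{k>0}u_k(s)\alpha_{-k}\alpha_k+O(\eps^{s+1})$.

Altogether,
\[
\widehat W_s-\omega_{N+Q}(W_s)=b_2\cL+b_3\cT+\frac{\eps^s}m\sum_{k>0}u_k(s)\alpha_{-k}\alpha_k+O(\eps^{s+1}\log R).
\]
Since $W_s$ commutes with $p_1$, the left side vanishes at level one. Taking $Q=0$ and $Q=1$ gives $b_2=-\eps^su_1(s)/m$ and $b_3=0$, up to the stated error. Conjugation by $G^{1/2}=1+O(\eps^2)$ does not change the result to this accuracy. \QED

\section{Concluding remarks}\label{sec:Con}
The two parts of the collective field Hamiltonian \eqref{H3} have different microscopic origins. The cubic part comes from the curvature of the trap, and its coefficient is fixed by the filling fraction. The non-local part comes from the tail of the interaction. The deformed CS model thus describes the electrons and quasi-holes of a Laughlin edge at one tuned value of an inverse-square repulsion, but not for short range forces.

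Several questions remain. We have not computed the constants $\sigma$, $\kappa$ and $\kappa_U$, or shown that they are non-zero. The numerical results in \cite{FBS2,NC1} indicate a non-zero cubic dispersion. Our estimates are not uniform in the level, so they do not cover macroscopic deformations of the droplet. Finally, Lemma~\ref{Lem:loc} uses that fermion fields are bounded, and bosonic states would need a substitute for it.

\appendix
\section{Computation details and proofs}\label{app}

\subsection{Apropos Section~\ref{sec:model}}\label{app:loc}
We prove Lemma~\ref{Lem:loc}. Related Lieb-Robinson bounds for continuum fermions are in \cite{GNRS,BDN}. We may take all observables to have definite parity, and $[\cdot,\cdot]$ denotes the graded commutator in this subsection.

Let $\chi$ be one of the operators $c_j+c_j^*$ and $\ii(c_j-c_j^*)$. The map $A\mapsto\frac12(A\pm\chi A\chi)$, with the sign given by the parity of $A$, is a contraction that deletes the monomials containing $\chi$. It changes $A$ by at most $\frac12\|[\chi,A]\|$. Put $d_j(A)\equiv\|[c_j,A]\|+\|[c_j^*,A]\|$. For $A$ in the norm closure of $\bigcup_l\cA_l$ we obtain
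\begin{equation}\label{cond}
\dist(A,\cA_l)\leq\sum_{j\geq l}d_j(A),\qquad\|[A,B]\|\leq2\|B\|\sum_{j<l}d_j(A)\quad(B\in\cA_l).
\end{equation}
We also use
\begin{equation}\label{coh}
c_j=\int\overline{e_j(w)}\,\ee^{-|w|^2/2}c(w)\,dw,\qquad|e_j(w)|\,\ee^{-|w|^2/2}\leq\ee^{-(|w|-\sqrt j)^2/2}.
\end{equation}

(d) By \eqref{H} and \eqref{coh}, $[H,c(w)]$ is an integral of products $c(w_1)^*c(w_2)c(w_3)$, with a kernel that has Gaussian decay in each $w_i-w$. Let $\phi_t(w)$ be the larger of the two norms in (d). The Leibniz rule gives, for $t\geq0$,
\[
\phi_t(w)\leq\ee^{-|w-w'|^2/2}+C\int_0^t\!\!\int\ee^{-c|w-u|^2}\phi_{t'}(u)\,du\,dt' .
\]
Since $\phi_t\leq2$, iteration proves (d). Negative $t$ is treated in the same way. The bound holds uniformly if the integral in \eqref{H} is restricted to a disc. By Duhamel's formula, the restricted evolutions of $c(w)$ converge in norm as the disc grows. So \eqref{cond} applies to time evolved observables.

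(a) Let $\Theta$ be $\tau_w$ or the time evolution, and let $\Lambda$ be $\jb w$ or $\jb t$, respectively. In both cases $\|[\Theta c(u),c(u')^\#]\|\leq C\ee^{C\Lambda-|u-u'|}$. By \eqref{coh},
\[
\|[\Theta c_i,c_j^\#]\|\leq C\jb i\jb j\,\ee^{C\Lambda+\sqrt i-\sqrt j}.
\]
For $B\in\cA_l$, the two inequalities in \eqref{cond} then give $\dist(\Theta B,\cA_{l'})\leq C_p\|B\|\,l'^{-p}$ whenever $l'\geq C(l+\Lambda^2)$. Approximating $A$ in $\cA_l$, with $l$ proportional to $l'$, yields $\|\Theta A\|_p\leq C\Lambda^{2p}\|A\|_p$.

(b) Approximate $A$ and $B$ in $\cA_l$ with $l=\lceil|w|\rceil$. By \eqref{coh}, the overlaps $\langle e_i,D_we_j\rangle$ with $i,j<l$ decay faster than any power of $|w|$. Using the second inequality in \eqref{cond} twice gives the claim in operator norm. The other norms follow from (a) and $\|X\|_p\leq2\|X\|^{1/2}\|X\|_{2p}^{1/2}$.

(c) Let $\Pi_l$ project onto the span of $e_0,\ldots,e_{l-1}$. In a commutator with an element of $\cA_l$ we may replace $T$ by $T-(1-\Pi_l)T(1-\Pi_l)$. The second quantization of this operator is bounded by its trace norm, which is at most $\eta l^{p+1}$. Now write $A$ as a telescoping sum of approximants in $\cA_{2^i}$. For $T=z^a\partial^b$ the commutator also maps $\cA_l$ into $\cA_{l+a+b}$, which gives continuity on $\cS$. \QED

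\subsection{Apropos Section~\ref{sec:Main}}\label{app:q}

\subsubsection{Derivation of \eqref{qleak}}
Let $\Psi$ be a polynomial zero mode, and write $z_{1,2}=\zeta\pm y$. Up to the factor $\binom N2^{1/2}$ and a sign, $b_{\ell,d}$ extracts the coefficient of $y^\ell\zeta^{d-\ell}$ and multiplies it by $\|y^\ell\zeta^{d-\ell}\|=(2^{-d}\ell!(d-\ell)!)^{1/2}$. We decompose
\[
q_k\Psi=(z_1^{-k}+z_2^{-k})\Psi+\sum_{i\geq3}T_i^{(k)}\Psi-(\text{polar parts in }z_1\text{ and }z_2).
\]
For $\zeta\neq0$ the first two terms vanish to order $m$ at $y=0$, so they do not contribute for $\ell<m$.

The polar part in $z_1$ consists of the monomials $z_1^{i-k}z_2^j$ with $i<k$, with coefficients $c_jc_i\Psi/\sqrt{N(N-1)\,i!\,j!}$. The polar part in $z_2$ is similar. Only $j=d+k-i$ contributes, and the coefficient of $y^\ell\zeta^{d-\ell}$ in such a monomial is $O(d^\ell)$. Thus
\[
b_{\ell,d}\,q_kP=\sum_{i<k}\beta_{\ell di}\,c_{d+k-i}c_iP,\qquad\beta_{\ell di}=O(d^\ell2^{-d/2}),
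\]
with numbers $\beta_{\ell di}$ independent of $N$. By \eqref{H}, $Hq_kP=XP$, where $X\equiv\sum\beta_{\ell di}\,b_{\ell,d}^*c_{d+k-i}c_i$. The exponential decay in $d$ shows that $X\in\cS$. By \eqref{filter}, $X_k\equiv X^\circ$ satisfies \eqref{qleak}.

\subsubsection{Derivation of \eqref{qTaylor}}
On the one-particle space, let $B\equiv R^kD_R^*T^{(k)}D_R$ and $\Pi\equiv D_R^*\Pi_kD_R$. Then
\[
\|B\|\leq R^k,\qquad B(1+\eps z)^k=1,\qquad(1+\eps z)^kB=1-\Pi .
\]
Let $B_K\equiv\sum_{j<K}\binom{-k}j\eps^jz^j$. We have $(1+\eps z)^kB_K=1+\eps^Kh(z)$, where $h$ is a polynomial of fixed degree with bounded coefficients. It follows that
\[
B_K-B=\eps^KBh=B_K\Pi+\eps^KhB .
\]
By \eqref{coh}, $\|\Pi e_j\|\simeq0$ for $j\leq R$. Hence $\|\Pi e_j\|\leq C\eps^K\jb j^K$ for all $j$. We use the first expression for $B_K-B$ and the second for its adjoint, and obtain
\[
\|(B_K-B)e_j\|+\|(B_K-B)^*e_j\|\leq C\eps^{K-k}\jb j^q .
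\]
Since $K$ is arbitrary, Lemma~\ref{Lem:loc}(c) gives \eqref{qTaylor}.

\end{document}
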